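\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{cor}{Corollary}[subsection]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\begin{document}
\title{The Cone of $G_2$ Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Joyce's question of which cohomology classes on a compact 7-manifold
contain a torsion-free $G_2$ form. We answer it completely for a simply
connected resolution of a torus quotient: a class $a$ contains the 3-form of a
metric with holonomy $G_2$ if and only if $a\cup u\cup u<0$ for every nonzero
class $u$ of degree 2. The proof glues ALF gravitational instantons into product
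neighbourhoods of the singular set. We also show that on any 2-connected
manifold with holonomy $G_2$ and $b_3\geq3$ the necessary condition
$a\cup p_1<0$ is sufficient, apart from at most finitely many rays up to
diffeomorphism.
\end{abstract}

\section{Introduction}

The first compact manifolds with holonomy $G_2$ were found by Joyce in
\cite{J1}. Let $M$ be a closed, oriented, simply connected 7-manifold. A $G_2$
form $\varphi$ on $M$ determines a metric and an orientation, and is called
torsion-free if it is closed and co-closed. The metric then has holonomy $G_2$.
We call $a\in H^3(M,\R)$ a {\it $G_2$ class} if it contains a torsion-free $G_2$
form inducing the given orientation, and we write $\cP(M)$ for the set of $G_2$
classes. This is the image of the period map. Joyce proved that $\cP(M)$ is an
open cone and that its elements satisfy
\begin{equation}\label{ineq}
a\cup p_1(M)<0~,\qquad a\cup u\cup u<0\ \hbox{ for all }0\neq u\in H^2(M,\R)
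\end{equation}
(see \cite{J2}, sections 10.2 and 10.4). Let $\cJ(M)$ be the convex cone defined
by (\ref{ineq}).

Joyce asked what the image of the period map is (\cite{J2}, section 10.4; see
also \cite{Don}, section 3.3). The corresponding question for K\"ahler classes is
answered by Yau's theorem, and for K3 surfaces by the surjectivity of the period
map. In the $G_2$ case the gluing constructions of \cite{J1}, \cite{Kov},
\cite{CHNP} and \cite{JK} give classes near certain degenerate limits. There are
also global results on the topology of the moduli space (\cite{CGN}, \cite{CGH},
\cite{Her}, \cite{Tha}). To our knowledge $\cP(M)$ has not been determined for
any manifold with holonomy $G_2$. We will determine it for one such manifold, and
determine it up to countably many rays for many others. We proceed as follows.

In section 2 we construct diffeomorphisms which act on $H^3(M,\R)$ by
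transvections. We deduce that if $b_2(M)=0$, $b_3(M)\geq3$ and $\cP(M)$ is
nonempty, then $\cJ(M)-\cP(M)$ consists of at most finitely many orbits of
rational rays (Corollary \ref{two}). This covers the 2-connected twisted
connected sums of \cite{CHNP}. The idea of finding a set of periods through the
action of the mapping class group is due to Kapovich \cite{Kap} for Riemann
surfaces, and a similar idea was used by Verbitsky \cite{Ver} for hyperk\"ahler
manifolds. It cannot suffice for every class, because the orbit of a rational
class is discrete. For those classes we need new metrics.

In section 3 we prepare their local model, a Ricci-flat K\"ahler metric on the
resolution of $(\R^3\times S^1)/\pm1$ whose exceptional curves have arbitrary
area.

In section 4 we prove the main result, Theorem \ref{main}. It gives a simply
connected manifold $M$ with $b_2=6$ and $b_3=13$ for which
\[\cP(M)=\cJ(M)\cong(0,\infty)^3\times\R^{10}.\]
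The construction rests on an idea from Goldstein's paper \cite{Gol}. To fiber a
Joyce manifold by coassociative tori, he enlarges the neighbourhood of a singular
torus along the fibers, writes the enlarged neighbourhood as the product of $T^3$
with a 4-manifold, and changes just one of the three 2-forms on that 4-manifold.
The $G_2$ form stays closed whichever K\"ahler form is used. We enlarge the
neighbourhood along one circle and use the extra room to give the exceptional
cycles any positive periods. We then add to the class a large multiple of the
classes of four coassociative torus fibers. This makes the torsion small, and by
section 2 it can be undone by a diffeomorphism.

Two questions remain open. We do not know whether the exceptional rays of
Corollary \ref{two} really occur. We also do not know the image of a single
connected component of the space of torsion-free forms.

\section{Diffeomorphisms and $G_2$ classes}
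\subsection{Transvections}
Throughout this section $M$ is a closed, oriented, simply connected 7-manifold.
Put
\[K=\{b\in H^3(M,\Q)~|~b\cup p_1(M)=0,\ \ b\cup u\cup u'=0
\hbox{ for all }u,u'\in H^2(M,\Q)\}\]
and let $K_\R$ be its real span. For $b\in K$ and $x\in H_3(M,\Q)$ with $b(x)=0$
we define a transvection of $H^3(M,\R)$ by
\[\tau_{b,x}(a)=a+a(x)\,b.\]
We say that a linear map is {\it realized} if it equals $f^{\ast}$ for an
orientation preserving diffeomorphism $f$ of $M$.

\begin{thm}\label{trans}
For $b$ and $x$ as above there is an integer $N>0$ such that $\tau_{b,Nx}$ is
realized.
\end{thm}
Remark: Statements of this kind go back to Sullivan's work on mapping class
groups \cite{Sul}. We give a direct proof by moving a sphere around a loop, in
the spirit of the barbell diffeomorphisms of Budney and Gabai \cite{BG}.

\medskip\noindent
{\bf Proof}: We may replace $b$ and $x$ by nonzero integer multiples. For a
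simply connected space the rational Hurewicz map is onto in degree 3, and in
degree 4 its image is the annihilator of the products of classes of degree 2. So
we can assume that $x$ is represented by an embedded sphere $S^3\subset M$, and
that the Poincar\'e dual of $b$ is represented by a map $\eta:S^4\to M$.

The normal bundle of $S^3$ is trivial. Let $E$ be the complement of an open
tubular neighbourhood of it. Then $E$ is simply connected and
$\pi_4(M,E)=H_4(M,E)=\Z$. The image of $\eta$ in this group is $\pm b(x)=0$, so
we can assume that $\eta$ maps into $E$. Let
\[M'=E\cup(D^4\times S^3)\]
be the result of surgery on our sphere. Let $j_0:D^4\times S^3\to M'$ be the
inclusion and $\Sigma=0\times S^3$ its core. The meridian
$\mu=\partial D^4\times pt$ lies in $E$ and represents $\pm x$ in $M$.

Let $F$ be the oriented frame bundle of $M'$. The obstruction to lifting $\eta$
to $F$ lies in $\pi_3(SO(7))=\Z$ and is detected by $p_1$. It vanishes because
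$b\cup p_1=0$. After trivializing the tangent bundle of $D^4\times S^3$, the
derivative of $j_0$ gives a map $\Sigma\to F$. We change the constant homotopy
$\Sigma\times I\to F$ by adding the lift of $\eta$ inside a small 4-ball. By the
Smale-Hirsch theorem the resulting homotopy class is induced by a loop of
immersions $j_t:D^4\times S^3\to M'$, equal to $j_0$ for $t$ near $0$ and $1$.
The track of $\Sigma$ is an immersed cylinder $C$ in the 8-manifold $M'\times I$.
It has a normal framing which is standard near both ends, and it is homotopic rel
boundary to the sum of $\Sigma\times I$ and $\eta$.

We claim that $C$ can be made embedded. Make its double points transverse and let
$C'$ be its push-off along the framing. The signed number of double points is
$\frac12C\cdot C'$, and this depends only on the homotopy classes rel boundary.
We can represent $C$ by $\Sigma\times I$ joined to a copy of $\eta$ in
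$E\times\frac13$, and $C'$ by a parallel cylinder joined to a copy of $\eta$ in
$E\times\frac23$. These are disjoint, so $C\cdot C'=0$. By the Whitney trick $C$
is regularly homotopic to an embedding, rel a neighbourhood of its boundary. The
framing is carried along. So $C$ has a tubular neighbourhood
$D^4\times S^3\times I$ which agrees with $j_0$ at both ends.

Let $Z$ be the closure of the complement of this neighbourhood. It is a cobordism
from $E$ to $E$ with a given product structure over $\partial E$. It is simply
connected by general position, and $H_{\ast}(Z,E\times0)=0$ by the Mayer-Vietoris
sequence. By the h-cobordism theorem there is a diffeomorphism $E\times I\to Z$
which is the identity on $E\times0$ and near $\partial E\times I$. At the other
end it gives a diffeomorphism $f$ of $E$, and we extend $f$ to $M$ by the
identity.

Every class in $H_3(M)$ is represented by a cycle $z$ in $E$. The chain
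$z\times I$ meets $C$ with total multiplicity $\pm b(z)$. Hence
$z\times1-z\times0$ is homologous in $Z$ to $\pm b(z)\mu$. Also $z\times0$ is
homologous in $Z$ to $f(z)\times1$. Since $E\times1\to Z$ is a homotopy
equivalence, we get $f_{\ast}z=z\pm b(z)x$ in $H_3(M)$, with a sign independent
of $z$. So one of $f$, $f^{-1}$ realizes $\tau_{b,x}$. \quad Q.E.D.

\subsection{Orbits of $G_2$ classes}
The set $\cP(M)$ is invariant under all realized maps. We call a class
{\it irrational} if it is not a real multiple of a rational class.

\begin{thm}\label{irr}
Suppose that $\dim K\geq2$ and that $a$ is irrational. If $a+K_\R$ contains a
$G_2$ class, then $a$ is a $G_2$ class.
\end{thm}
{\bf Proof}: Let $V\subset H^3(M,\Q)$ be the smallest subspace whose real span
contains $a$. Then $\dim V\geq2$. By (\ref{ineq}) we have $a\cup p_1\neq0$, so
$V$ is not contained in $K$.

Let $0\neq b\in K$. The values of $a$ on $\ker b\subset H_3(M,\Q)$ form a
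$\Q$-subspace of $\R$. Its dimension is $\dim V-1$ if $b\in V$, and $\dim V$
otherwise. So this dimension is at least 2 for all $b$ outside at most one line
in $K$. Take such a $b$. The elements $x\in\ker b$ for which $\tau_{b,x}$ is
realized form a subgroup, which spans $\ker b$ by Theorem \ref{trans}. The image
of this subgroup under $a$ has rank at least 2, so it is dense in $\R$. Thus the
closure of the orbit of $a$ contains the line $a+\R b$.

These lines are dense in $a+K_\R$. So the orbit of $a$ meets the open invariant
set $\cP(M)$. \quad Q.E.D.

\begin{cor}\label{two}
Suppose that $b_2(M)=0$, $b_3(M)\geq3$ and $\cP(M)$ is nonempty. Then every class
with $a\cup p_1(M)<0$ is a $G_2$ class, except possibly for those on finitely
many orbits of rational rays under the diffeomorphisms of $M$.
\end{cor}
{\bf Proof}: Here $K$ is the annihilator of $p_1$. Choose a rational class $a_0$
with $a_0\cup p_1=-1$. Since $\cP(M)$ is a cone, it meets $a_0+K_\R$, and it is
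enough to study this hyperplane. All irrational classes on it are $G_2$ classes
by Theorem \ref{irr}.

Let $\Lambda\subset K$ be the group of those translations of the hyperplane which
are restrictions of realized maps. It is discrete, because diffeomorphisms
preserve integral cohomology. Taking $x$ dual to $p_1$ in Theorem \ref{trans}
shows that $\Lambda$ spans $K$. The realized maps $\tau_{b,x}$ with $a_0(x)=0$
fix $a_0$ and generate a group $\Gamma$ of automorphisms of the torus
$K_\R/\Lambda$. This group contains a nontrivial power of every transvection of
$K$, so it is Zariski dense in $SL(K_\R)$.

By a theorem of Guivarc'h and Starkov \cite{GS} and of Muchnik \cite{Muc}, a
proper closed subset of $\R^k/\Z^k$, $k\geq2$, which is invariant under a Zariski
dense subgroup of $SL(k,\Z)$ is finite. We apply this to the image in
$K_\R/\Lambda$ of the complement of $\cP(M)$. \quad Q.E.D.

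\section{K\"ahler geometry of the local model}
\subsection{K\"ahler forms with large exceptional curves}
Let $(z,\zeta)$ be coordinates on $(\C/i\Z)\times\C=\R^3\times S^1$, and let $r$
be the distance to the origin in $\R^3$. The flat K\"ahler form is
\[\omega_0=\ddb\rho~,\qquad\rho=(Re\,z)^2+\tfrac12|\zeta|^2.\]
The quotient by $\pm1$ has two singular points. Let $Y$ be its minimal
resolution. The form $\Omega=dz\wedge d\zeta$ extends to a holomorphic volume
form on $Y$.

Consider the maps which change the signs of some of the four real coordinates,
possibly add $\frac12$ to $Im\,z$, and send $\omega_0$ to $\pm\omega_0$. They form
a finite group $H$, which acts on $Y$ by holomorphic and antiholomorphic maps.

\begin{lem}\label{kahler}
For every $A>0$ there is an $H$-invariant function $v_A$, smooth away from the
exceptional curves and zero outside a compact set, such that
$\omega_A=\omega_0+\ddb v_A$ extends to a K\"ahler form on $Y$ for which both
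curves have area $A$.
\end{lem}
{\bf Proof}: For $A$ up to some $\epsilon>0$ this is the usual gluing of the
Eguchi-Hanson potential to the flat one in two small balls. Let $A>\epsilon$ and
$\lambda=A/\epsilon$. Choose a concave function $h$ with $h'(\rho)=\lambda$ near
the support of $v_\epsilon$, with $h(\rho)=\rho$ for large $\rho$, and with
$|\rho h''|\leq\frac14$. This is possible because $\int^{\infty}d\rho/\rho$
diverges. Put $v_A=\lambda v_\epsilon+h(\rho)-\rho$.

Near the support of $v_\epsilon$ we get $\omega_A=\lambda\omega_\epsilon$.
Elsewhere we use $i\partial\rho\wedge\bar\partial\rho\leq2\rho\,\omega_0$ and
$h'\geq1$ to get
$\omega_A=\ddb h(\rho)\geq(h'+2\rho h'')\omega_0\geq\frac12\omega_0$.
\quad Q.E.D.

\medskip\noindent
We will also need the form $\kappa=\omega_2-\omega_1$. It is smooth, closed and
compactly supported, and has integral 1 over each exceptional curve. Away from
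these curves it equals $\ddb(v_2-v_1)$.

\subsection{Ricci-flat metrics}
The following metrics are ALF gravitational instantons of type $D_2$. They were
first constructed by Hitchin \cite{Hit}. See \cite{BM} for small $A$, \cite{CC}
for their classification, and \cite{Fos} for their use in collapsing K3 surfaces.
We need them on the fixed complex surface $Y$ and with a decaying potential, so
we include a proof.

\begin{thm}\label{alf}
For every $A>0$ there is a smooth $H$-invariant function $u_A$ on $Y$ such that
$\omega=\omega_A+\ddb u_A$ is a K\"ahler form,
$\omega^2=\frac12\Omega\wedge\bar\Omega$, and $|\nabla^ku_A|=O(r^{-1-k})$ for all
$k\geq0$.
\end{thm}
{\bf Proof}: We use the following case of Hein's version of the Tian-Yau theorem
(\cite{Hei}, Proposition 4.1, with volume growth exponent 3). Let $\omega_A$ be a
K\"ahler form on $Y$ equal to $\omega_0$ outside a compact set, and let $f$ be
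smooth and compactly supported. Then there is a smooth $u$, bounded in $C^4$, for
which $\omega_A+\ddb u$ is K\"ahler and $(\omega_A+\ddb u)^2=e^f\omega_A^2$. We
define $f$ by $e^f\omega_A^2=\frac12\Omega\wedge\bar\Omega$. It remains to prove
decay and invariance.

Let $p$ be a point with $r=r(p)$ large, and lift $u$ to the ball $B$ of radius
$r/2$ around $p$ in $\C^2$. The function $r^{-2}u(p+r\,\cdot)$ has uniformly
bounded $C^2$ norm and solves the flat Monge-Amp\`ere equation. By the
Evans-Krylov and Schauder estimates all its derivatives are bounded on a smaller
ball, independently of $p$. On $B$ the equation reads
\begin{equation}\label{lin}
(2\omega_0+\ddb u)\wedge\ddb u=0.
\end{equation}
We view this as a linear, uniformly elliptic equation for $u$, whose coefficients
are now known to be uniformly smooth at scale $r$. So for any constant $c$ and
any $k\geq1$
\begin{equation}\label{sch}
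|\nabla^ku|(p)\leq C_k\,r^{-k}\sup_B|u-c|.
\end{equation}
In particular $\nabla u=O(r^{-1})$, and $\Delta u=O(r^{-4})$ by (\ref{lin}).

Let $\bar u$ be the average of $u$ over the circle. It is a bounded function
outside a ball in $\R^3$ with $\Delta\bar u=O(r^{-4})$. After subtracting a
Newtonian potential, which is $O(r^{-1})$, it becomes a bounded harmonic
function. So $\bar u=c+O(r^{-1})$ for some $c$. Also $u-\bar u=O(r^{-1})$ by the
gradient bound. We put $u_A=u-c$, and (\ref{sch}) gives the stated decay.

For $g\in H$ the function $u_A\circ g$ solves the same equation. Its difference
with $u_A$ tends to 0 and satisfies a linear elliptic equation with no zeroth
order term. It vanishes by the maximum principle. \quad Q.E.D.

\section{The $G_2$ classes on a resolved torus quotient}
\subsection{The manifold}
Let $s,x_1,y_1,x_2,y_2,x_3,y_3$ be coordinates on $T^7=\R^7/\Z^7$. The index $k$
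will be taken mod 3. The flat $G_2$ form is
\[\varphi_0=\sum_k ds\,dx_k\,dy_k+dx_1dx_2dx_3-\sum_k dx_k\,dy_{k+1}dy_{k+2}.\]
We call the seven triples of coordinates which occur here {\it lines}. Any two
lines have exactly one coordinate in common. Define
\[\alpha_k:(s,y_k,x_{k+1},x_{k+2})\mapsto(-s,\,-y_k,\,\tfrac12-x_{k+1},\,-x_{k+2}),\]
the other three coordinates being fixed. Let $\sigma_k$ add $\frac12$ to the same
four coordinates, and put $\beta_k=\alpha_k\sigma_k$. These maps preserve
$\varphi_0$ and generate a group $G\cong\Z_2^6$. A nontrivial translation in $G$
adds $\frac12$ to the coordinates outside some line. Everything is symmetric
under cyclic permutation of $k$.

\begin{lem}\label{sing}
Every element of $G$ other than $1,\alpha_k,\beta_k$ acts on some coordinate by
adding $\frac12$. The singular set of $T^7/G$ has six components, one for each of
the $\alpha_k$ and $\beta_k$. Each is a free quotient $T^3/\Z_2$, whose first
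real homology is spanned by the $x_k$-circle.
\end{lem}
{\bf Proof}: If $g\in G$ is not a translation, the coordinates which it does not
reflect form a line. The element $\alpha_1\alpha_2$ shifts one coordinate of its
line, namely $x_3$, and $\alpha_1\alpha_2\alpha_3$ shifts all three. A
translation in $G$ shifts an even number of coordinates of any line, so it cannot
cancel these shifts. The only translations which shift no coordinate of the line
of $\alpha_k$ are $1$ and $\sigma_k$. This proves the first claim. In particular
the product of two of the six involutions $\alpha_k,\beta_k$ has no fixed point,
so their fixed sets are disjoint.

Each of $\alpha_1,\beta_1$ fixes 16 tori, labelled by the values of
$(s,y_1,x_2,x_3)$. The translations in $G$ change any even number of these four
labels. The element $\alpha_2$ changes exactly one of them, namely $x_3$ for
$\alpha_1$ and $s$ for $\beta_1$. So $G$ is transitive on the 16 tori and the
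stabilizer has order 4. For $\alpha_1$ it is generated by $\alpha_1$ and
$\delta=\alpha_1\alpha_2\alpha_3\sigma_2\sigma_3$, where
\[\delta:(s,y_1,x_2,x_3\,;\,x_1,y_2,y_3)\mapsto
(-s,-y_1,x_2,x_3\,;\,x_1+\tfrac12,\tfrac12-y_2,\tfrac12-y_3).\]
For $\beta_1$ it is generated by $\beta_1$ and $\delta\sigma_1\sigma_2\sigma_3$.
In both cases the second generator shifts $x_1$ and reflects $y_2$ and $y_3$.
\quad Q.E.D.

\medskip\noindent
We now give the circles $s,x_k,y_k$ arbitrary lengths $l_0,l_k,m_k$, and let
$\varphi^{flat}$ be the corresponding rescaling of $\varphi_0$. Consider a fixed
torus of $\alpha_1$ or $\beta_1$, with labels $(s^0,y_1^0,x_2^0,x_3^0)$. Its
{\it tube} is the set where $s,x_2,x_3$ differ from $s^0,x_2^0,x_3^0$ by less
than $\frac18$. As in \cite{Gol} this is larger than a tubular neighbourhood: it
contains whole $y_1$-circles, and hence two fixed tori. Tubes for $k=2,3$ are
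defined by symmetry. Distinct tubes are disjoint, since their centers differ by
at least $\frac14$ in a coordinate which is restricted in both.

On our tube put
\[z=\frac{l_0(s-s^0)}{m_1}-i(y_1-y_1^0)~,\qquad
\zeta=\frac{l_2(x_2-x_2^0)+i\,l_3(x_3-x_3^0)}{m_1},\]
and $\theta_1=l_1dx_1$, $\theta_2=m_2dy_2$, $\theta_3=m_3dy_3$. For a closed
2-form $\omega$ on $Y$ we define closed forms on $T^3\times Y$ by
\begin{align*}
\varphi(\omega)&=m_1^2\,(\theta_1\wedge\omega+\theta_2\wedge Re\,\Omega
+\theta_3\wedge Im\,\Omega)-\theta_1\theta_2\theta_3,\\
\psi(\omega)&=\tfrac14m_1^4\,\Omega\wedge\bar\Omega
-m_1^2\,(\theta_2\theta_3\wedge\omega+\theta_3\theta_1\wedge Re\,\Omega
+\theta_1\theta_2\wedge Im\,\Omega).
\end{align*}
On the tube $\varphi^{flat}=\varphi(\omega_0)$. Wherever $\omega$ is K\"ahler and
$\omega^2=\frac12\Omega\wedge\bar\Omega$, the form $\varphi(\omega)$ is a
torsion-free $G_2$ form with Hodge dual $\psi(\omega)$.

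We resolve the quotient of each tube by its involution using $T^3\times Y$. An
element of $G$ maps tubes to tubes by the product of an isometry of $T^3$ with an
element of $H$, and it multiplies $\theta_1$ and $\omega_0$ by the same sign. So
we obtain a resolution $M$ of $T^7/G$, of the kind introduced by Joyce. As the
lengths vary these resolutions form a smooth bundle over a contractible base, and
we use a trivialization to identify them.

There are 13 natural 3-cycles on $M$, whose classes are preserved by this
identification. Let $W_k$, $V_k$ and $V_0$ be the images of coordinate 3-tori
along the lines $(x_k,y_{k+1},y_{k+2})$, $(s,x_k,y_k)$ and $(x_1,x_2,x_3)$. We
choose them disjoint from the singular set and orient them by $\varphi_0$. For
the $j$-th singular component, coming from $\alpha_k$ or $\beta_k$ with $k=k(j)$,
let $E_j$ be the image of the product of the $x_k$-circle with an exceptional
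curve.

\begin{lem}\label{top}
1) $M$ is simply connected, and these 13 cycles form a basis of $H_3(M,\Q)$.

2) $H^2(M,\Q)$ has a basis $u_1,\ldots,u_6$ such that $u_i\cup u_j=0$ for
$i\neq j$, and $u_j^2$ is dual to $c_jW_{k(j)}$ with $c_j\neq0$.

3) $K$ consists of the classes which vanish on $W_1,W_2,W_3$.
\end{lem}
{\bf Proof}: Consider the lifts to $\R^7$ of elements of $G$. Products of two
lifts of $\alpha_k$ with fixed points give all integer translations in the four
reflected coordinates. Since the $\alpha_k$ and $\beta_k$ generate $G$, the lifts
with fixed points generate all lifts. By Armstrong's theorem \cite{Arm}, $T^7/G$
is simply connected. The resolution replaces singular points by 2-spheres, so it
does not change the fundamental group.

The second generator in the proof of Lemma \ref{sing} acts on the normal space by
$(z,\zeta)\mapsto(-z,\zeta)$. So it preserves the orientation of the exceptional
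curve. By the standard computation for such resolutions (\cite{J2}, chapter 12),
$H_q(M,\Q)$ is the direct sum of $H_q(T^7,\Q)^G$ and of the groups $H_{q-2}$ of
the six singular components. There are no invariant classes in $H_2(T^7,\Q)$, and
those in $H_3(T^7,\Q)$ are spanned by the seven lines. This gives 1).

For $u_j$ we take the duals of the six exceptional divisors, which are disjoint.
An exceptional curve in $Y$ has square $-2$. So $u_j^2$ is dual to a nonzero
multiple of $T^3\times pt$, which is homologous to $W_{k(j)}$. This gives 2).

Finally, $M$ has a metric which is flat outside the tubes and is locally the
product of a flat $T^3$ and a metric on $Y$ inside them. Its Pontryagin form
comes from compactly supported 4-forms on $Y$. So $p_1(M)$ is dual to a
combination of the $W_k$, and 3) follows from 2). \quad Q.E.D.

\subsection{Torsion-free forms with prescribed periods}
Let $b_{\ast}\in K$ be the class with $b_{\ast}(V_i)=1$ for $i=0,\ldots,3$ which
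vanishes on the other nine cycles. Fixing the three coordinates of $V_i$ gives a
fibration of $T^7$ by coassociative tori, whose generic fiber misses the singular
set. The class $b_{\ast}$ is a combination of the Poincar\'e duals of these four
fibers.

\begin{thm}\label{glue}
Let $a\in H^3(M,\R)$ satisfy $a(W_k)>0$ and $a(E_j)>0$ for all $k$ and $j$. Then
$a+nb_{\ast}$ is a $G_2$ class for all sufficiently large real $n$.
\end{thm}
The proof uses Joyce's existence theorem (\cite{J2}, Theorem 11.6.1), which we
quote in the form given in \cite{JK}, section 2.3.

\begin{thm}[Joyce]\label{joyce}
Given $C>0$ there is $t_0>0$ with the following property. Let $0<t\leq t_0$. Let
$\varphi$ be a closed $G_2$ form and $\psi$ a closed 4-form on a compact
7-manifold, and put $\xi=\ast\varphi-\psi$. Suppose that in the metric of
$\varphi$
\[\|\xi\|_{C^0}\leq Ct^{1/2},\qquad\|\xi\|_{L^2}\leq Ct^4,\qquad
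\|d\xi\|_{L^{14}}\leq C,\]
that the injectivity radius is at least $t/C$, and that the curvature is bounded
by $Ct^{-2}$. Then $[\varphi]$ contains a torsion-free $G_2$ form, which is
$C^0$-close to $\varphi$.
\end{thm}
The number $t_0$ does not depend on the volume or the diameter of the manifold.

\medskip\noindent
{\bf Proof of Theorem \ref{glue}}: All constants below may depend on $a$ but not
on $n$.

{\it The lengths.} We choose them so that $\varphi^{flat}$ has the required
periods on the seven tori:
\[l_km_{k+1}m_{k+2}=a(W_k),\qquad l_0l_km_k=a(V_k)+n,\qquad
l_1l_2l_3=a(V_0)+n.\]
These equations determine in turn $m_1m_2m_3$, $l_0$, $l_km_k$ and $l_k/m_k$ as
products of powers of the right hand sides. The four quantities have orders
$n^{-1/2}$, $n^{5/6}$, $n^{1/6}$ and $n^{1/2}$. Put $t=n^{-1/6}$ and
$L=t^{-3}=n^{1/2}$. Then
\begin{equation}\label{len}
m_k\sim t,\qquad l_k\sim tL,\qquad l_0\sim tL^2,
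\end{equation}
where $\sim$ means that the ratio is a positive constant plus $O(1/n)$. The
essential point is that $l_km_k^2\sim1$. So there are constants $A_j>0$ with
\[\frac{a(E_j)}{l_km_k^2}=A_j+\epsilon_j~,\qquad\epsilon_j=O(L^{-2}),\qquad
k=k(j).\]

{\it The closed forms.} By (\ref{len}) there is a constant $c>0$ such that every
tube contains the region $r\leq3R$, where $R=cL$. Let $\chi$ be a fixed cutoff
function equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. On the tubes of the
$j$-th component we use the form
\[\omega'_j=\omega_{A_j}+\ddb\big(\chi(r/R)\,u_{A_j}\big)+\epsilon_j\kappa\]
with the notation of section 3. For large $n$ the supports of $v_{A_j}$, $v_1$
and $v_2$ lie in $r<R$, and $\omega'_j=\omega_0$ for $r\geq2R$. Let $\varphi_n$
and $\psi_n$ be $\varphi(\omega'_j)$ and $\psi(\omega'_j)$ on these tubes, and the
flat forms outside all tubes. The potentials are $H$-invariant, so $\varphi_n$
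and $\psi_n$ are well defined closed forms on $M$.

Away from the exceptional set $\omega'_j-\omega_0$ is $\ddb$ of a function
supported in the tube. So $\varphi_n-\varphi^{flat}$ is exact there, and the
periods over the seven tori are unchanged. The period over $E_j$ is
$l_km_k^2(A_j+\epsilon_j)=a(E_j)$. By Lemma \ref{top}
\[[\varphi_n]=a+nb_{\ast}.\]

{\it The estimates.} For the moment we divide all lengths by $t$. Then the
factors $m_k$ are bounded above and below, and the 3-torus in each tube has
volume $O(L)$. The form $\omega'_j$ is equal to $\omega_0$ or to the Ricci-flat
form of Theorem \ref{alf} except in two regions.

1) On $R\leq r\leq2R$ it differs from $\omega_0$ by $O(L^{-3})$, together with
all derivatives. The corresponding part of $M$ has volume $O(L^4)$.

2) On the support of $\kappa$ it differs from the Ricci-flat form by $O(L^{-2})$,
together with all derivatives. This part of $M$ has volume $O(L)$.

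Hence $\varphi_n$ is a $G_2$ form for large $n$. The error
$\xi=\ast\varphi_n-\psi_n$ is supported in these two regions, and both $\xi$ and
$d\xi$ obey the pointwise bounds just given. So
\[\|\xi\|_{L^2}^2=O(L^{-6}\cdot L^4+L^{-4}\cdot L)=O(L^{-2}),\]
and $\|\xi\|_{C^0}$ and $\|d\xi\|_{L^{14}}$ are also $O(L^{-1})$.

Up to these small errors the metric is locally flat, or locally the product of a
flat 3-torus with one of six fixed metrics on $Y$, scaled by a factor bounded
above and below. Those metrics have bounded curvature and positive injectivity
radius. All seven circles have length bounded below, so by Lemma \ref{sing} the
elements of $G$ without fixed points move every point by a distance bounded
below. Thus the curvature of $M$ is uniformly bounded and its injectivity radius
is uniformly bounded below.

We return to the original scale and recall that $L^{-1}=t^3$. We get
\[\|\xi\|_{C^0}=O(t^3),\qquad\|\xi\|_{L^2}=O(t^{13/2}),\qquad
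\|d\xi\|_{L^{14}}=O(t^{5/2}).\]
The curvature is $O(t^{-2})$ and the injectivity radius is at least a constant
times $t$. So Theorem \ref{joyce} applies for large $n$. \quad Q.E.D.

\subsection{The image of the period map}
\begin{thm}\label{main}
Let $M$ be the simply connected manifold of section 4.1, oriented by $\varphi_0$,
and let $a\in H^3(M,\R)$. The following are equivalent:

1) $a$ contains the 3-form of a metric with holonomy $G_2$, inducing the given
orientation.

2) $a\cup u\cup u<0$ for every nonzero $u\in H^2(M,\R)$.

3) $a(W_1)$, $a(W_2)$ and $a(W_3)$ are positive.

\noindent
In particular $\cP(M)=\cJ(M)$.
\end{thm}
{\bf Proof}: That 1) implies 2) is Joyce's inequality (\ref{ineq}). By Lemma
\ref{top}
\[a\cup\Big(\sum_j\lambda_ju_j\Big)^2=\sum_jc_j\lambda_j^2\,a(W_{k(j)}).\]
Theorem \ref{glue} gives a $G_2$ class which is positive on all the $W_k$, so all
the $c_j$ are negative. Hence 2) and 3) are equivalent.

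Suppose that 3) holds and let $w=a(W_1)$. Every $b\in K$ vanishes on $W_1$. So
Theorem \ref{trans} with $x=W_1$ gives an integer $N(b)>0$ and a diffeomorphism
which adds $N(b)\,w\,b$ to every class in $a+K_\R$.

First we take $b\in K$ with $b(E_j)=1$ for all $j$. A high power of the
corresponding diffeomorphism moves $a$ to a class $a'\in a+K_\R$ with $a'(E_j)>0$
for all $j$. Next we take $b=b_{\ast}$. This moves $a'$ to $a'+nb_{\ast}$, where
$n$ is any positive multiple of $N(b_{\ast})w$. For large $n$ this is a $G_2$
class by Theorem \ref{glue}. Pulling back the torsion-free form we get one in the
class $a$. Its metric has holonomy $G_2$ because $M$ is simply connected
(\cite{J2}, Proposition 10.2.2).

Finally $\cP(M)\subset\cJ(M)$ always holds, and every class in $\cJ(M)$
satisfies 2). \quad Q.E.D.

\medskip\noindent
Remark: The translations $\sigma_k$ ensure that each singular component
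contributes only one 3-cycle, which runs along a long circle. Joyce's first
example \cite{J1} has three cycles for each singular torus, and our gluing does
not prescribe all their periods. For that manifold the argument of Lemma
\ref{top} shows that $K$ has codimension 3 and that $\cJ$ is again defined by the
positivity of three torus periods. Joyce's construction, started from a
rectangular flat torus, gives these periods arbitrary positive values. So Theorem
\ref{irr} shows that every irrational class in $\cJ$ is a $G_2$ class. We have
not settled the rational classes in that example.

\end{document}
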